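\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\renewcommand\O{\mathcal O}
\newcommand\A{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\G{\mathcal G}
\newcommand\I{\mathcal I}
\newcommand\M{\mathcal M}
\newcommand\T{\mathcal T}
\newcommand\U{\mathcal U}
\newcommand\X{\mathcal X}
\newcommand\ZZ{\mathcal Z}
\newcommand\Mbar{\overline M}
\newcommand\bb{\mathsf b}
\newcommand\cc{\mathsf c}
\newcommand\nn{\mathsf n}
\newcommand\cone{\mathsf C}
\newcommand\Chow{\operatorname{Chow}}
\newcommand\Ob{\operatorname{Ob}}
\newcommand\Eu{\operatorname{Eu}}
\newcommand\Ch{\operatorname{CC}}
\newcommand\Sp{\operatorname{sp}}
\newcommand\tr{\operatorname{tr}}
\newcommand\at{\operatorname{at}}
\newcommand\ch{\operatorname{ch}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
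\newtheorem{defn}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title[Behrend cycles and BPS positivity]{\textbf{Behrend cycles and BPS positivity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
We construct a substitute for Behrend's function in the theory of stable pairs on an arbitrary nonsingular projective 3-fold. It is a conic cycle over the Chow variety which is determined locally along each curve and computes the push-forward of the virtual class.

These cycles take the BPS form in every class of positive anticanonical degree, and the resulting BPS cycles are effective. We obtain the local BPS theory for all classes on Fano 3-folds anticipated by Pandharipande and Thomas.

On Calabi-Yau 3-folds, we deduce that the local BPS invariants have effective characteristic cycles away from multiple cycles. The invariants of an isolated reduced curve, however singular, count the nonsingular curves into which it splits under deformation.
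\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Fix a nonsingular complex projective 3-fold $X$ and a nonzero effective class $\beta\in H_2(X,\Z)$. The stable pairs $\O_X\to F$ with $[F]=\beta$ and $\chi(F)=n$ form a projective scheme $P_n(X,\beta)$. By \cite{PT1}, it has a virtual class of dimension
$$d_\beta=\int_\beta c_1(T_X).$$
Taking the 1-cycle of $F$ gives a map
$$\pi\colon P_n(X,\beta)\to\Chow(X,\beta)\subset\PP,$$
where $\PP$ is the projective space in which the Chow forms lie.

If $X$ is Calabi-Yau, the degree of the virtual class is the Euler characteristic weighted by Behrend's function $\chi^B$ \cite{Beh}. Pandharipande and Thomas \cite{PT3} used $\pi_*\chi^B$ to attach BPS numbers $n_{g,C}$ to each curve $C$ in an irreducible class. They showed that $n_{g,C}=0$ unless
\begin{equation}\label{range}
g(\bar C)\le g\le g(C),
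\end{equation}
where $g(\bar C)$ and $g(C)$ are the geometric and arithmetic genera. They expected a similar theory for \emph{all} classes on Fano 3-folds, but noted that nothing was known to play the role of $\chi^B$ there \cite[Section 2.2]{PT3}. We supply the missing object, on every 3-fold.

A constructible function on $\PP$ is equivalent to its characteristic cycle, a conic cycle in $\Omega_\PP$. It is in this form that $\pi_*\chi^B$ generalises. We replace $\Omega_\PP$ by a coherent sheaf $\T$ whose fibre at a 1-cycle $z$ is $H^1$ of $T_X$ on a thick neighbourhood of the support $|z|$. Thus $\T$ records the first order deformations of $X$ near $|z|$. Cycles in $\T$, and their intersections $0^!$ with the zero section, are defined in Section \ref{one}.

\begin{thm}\label{A}
There is a canonical conic cycle $\cc(P_n(X,\beta))$ in $\T$, of dimension $d_\beta$ and with integer coefficients, with the following properties.
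\begin{enumerate}
\item[(i)] Near $z$, it depends only on the analytic germ of $X$ along $|z|$.
\item[(ii)] The equality
$$\pi_*[P_n(X,\beta)]^{vir}=0^!\,\cc(P_n(X,\beta))$$
holds in $A_{d_\beta}(\Chow(X,\beta))$ if $-K_X$ is nef, and holds modulo torsion in general.
\item[(iii)] If $X$ is Calabi-Yau, it pulls back to the characteristic cycle of $\pi_*\chi^B$ under the local maps $\Omega_\PP\to\T$ of Lemma \ref{theta}.
\end{enumerate}
\end{thm}

We call $\cc$ the \emph{Behrend cycle}. It is defined for products of moduli spaces as well, so we can form the term of class $\beta$ in the logarithm of the generating series,
\begin{equation}\label{log}
\mathsf F_\beta(q)=\sum_{k\ge1}\frac{(-1)^{k-1}}k
\sum_{\substack{\beta_1+\dots+\beta_k=\beta\\ n_1,\dots,n_k}}
\cc\Big(\prod_iP_{n_i}(X,\beta_i)\Big)\,q^{n_1+\dots+n_k}.
\end{equation}
The $\beta_i$ here are nonzero. If $d_\beta>0$, let $\Chow^\circ$ be the whole Chow variety. If $d_\beta=0$, let $\Chow^\circ$ be the open set of cycles which are not of the form $mz'$ with $m\ge2$.

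\begin{thm}\label{B}
Let $d_\beta\ge0$. Over $\Chow^\circ$,
$$\mathsf F_\beta(q)=\sum_{g\ge0}\bb_{g,\beta}\ q^{1-g}(1+q)^{2g-2+d_\beta}$$
for finitely many \emph{effective} cycles $\bb_{g,\beta}$ with integer coefficients. An integral curve $C$ can lie under the support of $\bb_{g,\beta}$ only in the range \eqref{range}.
\end{thm}

The cycle $\bb_{g,\beta}$ consists of directions in which a neighbourhood of $z$ can be deformed so that $z$ becomes a nonsingular connected curve of genus $g$. Reducible and nonreduced cycles $z$ are included.

For $d_\beta>0$, we obtain integral BPS classes $\nn_{g,\beta}=0^!\,\bb_{g,\beta}$. If $X$ is Fano, Theorems \ref{A} and \ref{B} give
\begin{equation}\label{fano}
1+\sum_{n,\beta}\pi_*[P_n(X,\beta)]^{vir}q^n=
\exp\Big(\sum_{g,\beta}\nn_{g,\beta}\,q^{1-g}(1+q)^{2g-2+d_\beta}\Big)
\end{equation}
in the rational Chow groups of the Chow varieties, with product given by addition of cycles. The same $\bb_{g,\beta}$ govern Gromov-Witten theory, see Proposition \ref{GW}.

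Effectivity has consequences for the original Calabi-Yau theory. Replacing each Behrend cycle in \eqref{log} by $\pi_*\chi^B$ gives a series of constructible functions $\mathsf F^B_\beta(q)$.

\begin{thm}\label{C}
Let $X$ be Calabi-Yau. Over $\Chow^\circ$,
$$\mathsf F^B_\beta(q)=\sum_{g\ge0}n_g\,q^{1-g}(1+q)^{2g-2},\qquad
n_g=\sum_Sa_{g,S}\,(-1)^{\dim S}\Eu_S,$$
where the $\Eu_S$ are local Euler obstructions of subvarieties and the $a_{g,S}$ are \emph{nonnegative} integers.
\end{thm}

We write $n_{g,C}$ for the value of $n_g$ at $C$. In an irreducible class, this is the invariant of \cite{PT3}. For isolated curves it is an enumerative count.

\begin{thm}\label{D}
Let $X$ be Calabi-Yau, and let the reduced curve $C$ be an isolated point of the Chow variety. Then $n_{g,C}$ is the number of nonsingular connected genus $g$ curves into which $C$ splits in a general member of a complete family\footnote{See Definition \ref{complete}.} of deformations of its neighbourhood. In particular $n_{g,C}\ge0$. If $C$ is integral, then
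\begin{enumerate}
\item[(i)] $n_{g(C),C}$ is the length of the Hilbert scheme at $C$,
\item[(ii)] $n_{g(\bar C),C}$ is the length of the space of stable maps at $\bar C\to X$,
\item[(iii)] $n_{g(C)-j,C}\ge\binom\delta j$ if $C$ is locally planar, where $\delta=g(C)-g(\bar C)$.
\end{enumerate}
\end{thm}

Both ends of \eqref{range} are therefore attained by every isolated integral curve. For locally planar curves and unweighted Euler characteristics, the genus 0 form of (ii) is due to Fantechi, G\"ottsche and van Straten \cite{FGS}, and positivity in all genera to Shende \cite{Sh}. Theorems \ref{C} and \ref{D} allow arbitrary space curve singularities. The BPS form in Theorem \ref{C} can also be approached through Toda's wall-crossing results \cite{To}, which do not give the signs.

We deform neighbourhoods of curves by the regluing method of Pardon \cite{Par}, and Section \ref{trans} is a version of his transversality argument. Following the strategy of Ionel and Parker \cite{IP}, he proved the Gromov-Witten/Pairs correspondence when $-K_X$ is nef. Together with \cite{Zi,DW}, this gives the numerical form of \eqref{fano}.

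Pardon patches his local deformations topologically. We show instead that their limits along the central fibre are independent of all choices, and so glue to algebraic cycles (Theorem \ref{key}). Curves of negative anticanonical degree, which spoil the dimension count, are removed by a Chern class argument in Section \ref{neg}.

Two things are left open. We prove no BPS formula at multiple cycles with $d_\beta=0$. We also do not lift $\cc$ to a perverse sheaf, as the definition of Maulik and Toda \cite{MT} would require.

\section{Regluing}\label{one}

\subsection{Cycles in a sheaf}
Let $\A$ be a coherent sheaf, and let $E\to\A$ be a surjection from a vector bundle. A closed subset of $E$ is \emph{saturated} if it is invariant under translation by the kernels of the maps of fibres $E|_y\to\A|_y$. A cycle is saturated if its components are.

\begin{defn}
A cycle of dimension $k$ in $\A$ is a saturated cycle in $E$ of dimension $k+\operatorname{rank}E$. Its intersection with the zero section of $E$ is denoted by $0^!$.
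\end{defn}

The choice of $E$ does not matter. Given $E_1$ and $E_2$, there are locally surjections $E_1\oplus E_2\to E_i$ over $\A$. Pull-back identifies the saturated cycles in the three bundles, independently of these surjections. The same definitions apply on analytic spaces and Deligne-Mumford stacks.

Write $Z=\Chow(X,\beta)$ and $d=d_\beta$. Let $\I\subset X\times\PP$ be defined by the $N$th power of the ideal of the incidence variety
$$\{(x,z)\,:\,z\in Z,\ x\in|z|\}.$$
With $p$ denoting projection along $X$, set
$$\T=R^1p_*(T_X\otimes\O_\I).$$
On sheaves with supports of relative dimension at most 1, the functor $R^1p_*$ is right exact and commutes with base change. In particular, $\T|_z=H^1(\I_z,T_X)$.

We always take $N\ge\deg\beta$, and increase $N$ when needed. The sheaves for larger $N$ surject onto $\T$, and we identify a cycle with its pull-backs. We fix a surjection $E\to\T$ from a bundle of rank $e$ on $\PP$.

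\subsection{Obstructions}
From now on, $M$ denotes one of the following:
\begin{itemize}
\item a product of spaces $P_{n_i}(X,\beta_i)$ with $\sum\beta_i=\beta$,
\item the space $\Mbar_h(X,\beta)$ of connected stable maps.
\end{itemize}
In the second case, we use rational coefficients. We write $\pi\colon M\to\PP$ for the Chow morphism and $\Ob$ for the obstruction sheaf. The normal cone of $M$ defines a cycle $\cone$ in $\Ob$ with $0^!\cone=[M]^{vir}$ \cite{BF,LT,Beh}.

The virtual tangent complex of $M$ is $Rp_*\G$ for a perfect complex $\G$ on $X\times M$ which is exact away from the curves. For pairs and maps respectively,
$$\G=R\mathcal Hom(I^\bullet,I^\bullet)_0[1],\qquad
\G=Rf_*\operatorname{Cone}(L_C^\vee\to f^*T_X),$$
where $I^\bullet=\{\O_X\to F\}$. For products, we take the direct sum. The complex $\G$ has no cohomology in negative degrees, by \cite[Section 1]{PT1} for pairs and by stability for maps.

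There is a natural morphism $T_X\to\G$, given for pairs by the trace-free Atiyah class. It takes the Kodaira-Spencer class of a deformation of $X$ to the obstruction to deforming the pair or map \cite{HT,BehGW}. We need to bound how much of $T_X$ it sees.

\begin{lem}\label{minors}
The morphism $T_X\to\G$ factors through $T_X/JT_X$ for an ideal $J$ whose zero locus lies on the curves. The same holds in families of 3-folds, and $J$ commutes with base change.
\end{lem}

\begin{proof}
The morphism factors through $\mathcal H^0(\G)$. Locally, represent $\G$ by a complex $G^\bullet$ of free modules. Let $r$ be the rank of $\partial\colon G^{-1}\to G^0$ away from the curves, and let $J$ be generated by its $r\times r$ minors. This ideal is independent of $G^\bullet$ and commutes with base change.

Let $a\in G^0$ be a cocycle. The minors of size $r+1$ of the matrix $(\partial\,|\,a)$ vanish away from the curves. They therefore vanish everywhere, since $p$ is smooth and the complement of the curves is dense in each fibre. By Cramer's rule, $Ja$ lies in the image of $\partial$. Hence $J$ annihilates $\mathcal H^0(\G)$.
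\end{proof}

Take $N$ so large that the subscheme defined by $J$ maps into $\I$. We obtain
\begin{equation}\label{kappa}
\kappa\colon\ \pi^*\T\twoheadrightarrow R^1p_*(T_X/JT_X)\to\Ob.
\end{equation}
Each identity below involves only finitely many spaces $M$, so one $N$ suffices for it.

\subsection{Complete families}
Fix $z\in Z$. Consider a coordinate polydisc $\{|t|\le2r,\ |y|\le\epsilon\}$ in $X$, where $y=(y_1,y_2)$, in which $|z|$ avoids $|y|=\epsilon$. We call the real hypersurface $|t|=r$ a \emph{cut}. It divides a small neighbourhood $U$ of $|z|$ into an inner and an outer part.

Choose finitely many disjoint cuts, and a linear map from a finite dimensional space $V$ to the holomorphic vector fields defined near them. Regluing the parts by the time 1 flows gives a family of open 3-folds
$$\X\to B$$
over a small ball $B\subset V$. Its central fibre is a neighbourhood of $|z|$; see \cite[Definition 5.2]{Par} and \cite[Section 2.2]{KT}. The Kodaira-Spencer class of $v\in V$ is the \v Cech class of the vector field. By restriction, we obtain $V\otimes\O\to\T$ near $z$. Two families with disjoint cuts combine to a family over the product of their bases.

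\begin{defn}\label{complete}
The family $\X\to B$ is \emph{complete} at $z$ if $V\to\T|_z$ is surjective.
\end{defn}

Completeness is an open condition on $z$.

\begin{lem}\label{exist}
There is a complete family at $z$ whose cuts avoid any finite set of given cuts.
\end{lem}

\begin{proof}
Choose a general point on each component of $|z|$, away from the given cuts. Take a small polydisc about it in which $|z|$ is the $t$-axis. The complement of these points in $\I_z$ is affine. So $H^1(\I_z,T_X)$ is spanned by finitely many principal parts, which lift to vector fields with poles along $t=0$.
\end{proof}

Let $\ZZ\to B$ be a neighbourhood of $(z,0)$ in the space of compact 1-cycles in the fibres $X_b$. The space $M$ extends to a relative moduli space, with a proper map
$$\pi\colon\M\to\ZZ$$
and a perfect obstruction theory over $B$. Its virtual class lies in Borel-Moore homology and has complex dimension $d+\dim V$. These analytic spaces are the ones used in \cite{Par}. Their construction is recalled in the Appendix.

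For a subset or cycle $S$ in $\ZZ$, let
$$\Sp(S)=\lim_{t\to\infty}\{(y,t\,b(y))\,:\,y\in S\}\ \subset\ Z\times V$$
be its specialisation to the normal cone of $b=0$. We use the same notation on $\M$. Specialisation extends to Borel-Moore homology, where it commutes with proper push-forward and Gysin maps \cite{Ve}.

\subsection{Transversality}\label{trans}
Let $\X\to B$ be complete at $z$.

\begin{lem}\label{onto}
Let $(y(\tau),b(\tau))$ be a holomorphic arc in $\ZZ$ centred at $(z,0)$. For small $\tau$, the map
$$V\to H^1\big(|y(\tau)|,T_{X_{b(\tau)}}\big)$$
is surjective.
\end{lem}

\begin{proof}
The reduced surface swept out by the supports is flat over the disc. Its central fibre $C_0$ has multiplicity at most $\deg\beta\le N$ along each component of $|z|$. So $C_0$ lies in $\I_z$ away from finitely many points, and $H^1(C_0,T_X)$ is a quotient of $\T|_z$. Now apply Nakayama's lemma.
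\end{proof}

\begin{prop}\label{dim}
Let $S$ be an irreducible component of $\ZZ$ at $(z,0)$, with general member $\sum m_iC_i$. Let $d_i=\int_{C_i}c_1(T_{X_b})$. Then
$$\dim S\le\dim V+\sum_id_i.$$
If equality holds, the $C_i$ are nonsingular and disjoint.
\end{prop}

\begin{proof}
Near a general point of $S$, the normalisations $\bar C$ of the supports $C=\bigcup C_i$ form a smooth family. By Lemma \ref{onto}, we may choose the point so that $V$ surjects onto $H^1(C,T_{X_b})$.

If $C$ is nonsingular, let $C'=\bar C$. Otherwise $\bar C\to X_b$ either identifies two points or ramifies at a point, and these points can be chosen holomorphically in the family. The map then factors through
$$f\colon C'\to X_b,$$
where $C'$ is obtained from $\bar C$ by making one node or one ordinary cusp. Let $k$ be the number of chosen points and $\delta'=\chi(\O_{\bar C})-\chi(\O_{C'})$. In the three cases,
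$$(k,\delta')=(0,0),\quad(2,1),\quad(1,1).$$

As $C'\to C$ is birational, $V$ surjects onto $H^1(C',f^*T_{X_b})$. The deformations of $(b,C',f)$ which preserve the singularity of $C'$ are therefore unobstructed. They form a space of dimension
$$\dim V+\chi(C',f^*T_{X_b})+\big(k-3\chi(\O_{\bar C})\big)
=\dim V+\sum_id_i+k-3\delta'.$$
Locally $S$ injects into this space, and the result follows.
\end{proof}

Let $\ZZ^-\subset\ZZ$ be the locus of cycles having a subcycle of negative anticanonical degree. It is closed and analytic, because addition of cycles is a finite map. Outside $\ZZ^-$, we have
$$\sum d_i\le\sum m_id_i=d.$$
So $\ZZ\setminus\ZZ^-$ has dimension at most $d+\dim V$. A component $S\not\subset\ZZ^-$ of exactly this dimension will be called \emph{principal}. By Proposition \ref{dim}, its general member is a disjoint union of nonsingular curves, with $m_i=1$ whenever $d_i>0$.

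\section{The Behrend cycle}\label{two}

Complete families exist only near a single cycle, and are not algebraic. The following result passes from them to a global algebraic class.

We use a standard notation. For a map $\kappa$ from a vector bundle $G$ to $\Ob$, choose a surjection $F\to\Ob$ from a bundle. Represent $\cone$ in $F\oplus G$ and intersect with $G$. The result is a class $\kappa^!\cone$ on $\kappa^{-1}\cone\subset G$.

\begin{thm}\label{key}
There are a saturated conic algebraic subset $\Gamma\subset\pi^*E$ and a class $\gamma\in A_{d+e}(\Gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] $0^!\gamma=[M]^{vir}$.
\item[(ii)] In the presentation $V\otimes\O\to\T$ given by any complete family, $\Gamma$ is $\Sp(\M)$ and the homology class of $\gamma$ is $\Sp[\M]^{vir}$.
\item[(iii)] $\Gamma\subset\kappa^{-1}\cone$, and $\gamma$ pushes forward to $\kappa^!\cone$.
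\end{enumerate}
\end{thm}

The proof occupies Sections \ref{graphs} and \ref{gluing}.

\subsection{Limits of graphs}\label{graphs}
Let $\X\to B$ be a complete family. Locally,\footnote{For stable maps, in the \'etale topology.} $\M$ and its obstruction theory are given by a \emph{chart}: a polydisc $A$ with coordinates $x$, a vector space $F$, and a holomorphic map
$$s\colon A\times B\to F$$
with zero locus $\M$. The relative obstruction sheaf $\Ob_\M$ is the cokernel of $\partial_xs$. The obstruction to moving in the base is $\partial_bs$.

The torus $(\C^*)^2$ acts on $(A\times B)\times F\times V$ by scaling $F$ and $V$. Let $G$ be the graph of $(s,b)$. For a positive rational number $\lambda=i/j$, define the cycle
$$D_\lambda=\lim_{t\to\infty}(t^i,t^j)\cdot G\ \subset\ M\times F\times V.$$
At the two ends, let
$$D_0=\lim_{u_1\to\infty}\lim_{u_2\to\infty}(u_1,u_2)\cdot G,\qquad
D_\infty=\lim_{u_2\to\infty}\lim_{u_1\to\infty}(u_1,u_2)\cdot G.$$
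The limits exist as analytic cycles, since all equations are polynomial along $F\times V$.

Then $D_0=\cone\times V$, while $D_\infty$ is the specialisation of the normal cone of $\M$. The next lemma is a form of Vistoli's rational equivalence \cite{Vi} between them, built from cycles which we will be able to glue.

\begin{lem}\label{fan}
Near any point, there are finitely many slopes $\lambda_k\in\Q_{>0}$ such that $D_\lambda$ is constant on each interval of $[0,\infty]\setminus\{\lambda_k\}$. For $\lambda\in\Q_{>0}$, the values just below and just above $\lambda$ are
$$\lim_{u\to0}(u,1)\cdot D_\lambda\qquad\text{and}\qquad\lim_{u\to\infty}(u,1)\cdot D_\lambda.$$
\end{lem}

\begin{proof}
The claim is clear if $s$ or $b$ is identically zero. Otherwise, blow up $A\times B$ until the ideals of $s$ and $b$ define divisors supported on one normal crossings divisor. Then $s$ and $b$ are sections of line subbundles $L_1\subset F\otimes\O$ and $L_2\subset V\otimes\O$. The cycle $G$ is the image of their graph under the proper equivariant map
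$$L_1\oplus L_2\to(A\times B)\times F\times V.$$
Limits commute with proper push-forward and can be computed locally. So we may assume $G\subset\C^m\times\C^2$ is the graph of two monomials.

The closure of $G$ is a point of the Chow variety of $(\PP^1)^{m+2}$. Its orbit map extends to a morphism from a complete toric surface. Take the $\lambda_k$ to be the slopes of the rays of the fan. The statement then says that each toric divisor joins the fixed points of the two adjacent cones.
\end{proof}

\subsection{Gluing}\label{gluing}
Three operations on charts have an evident effect on $D_\lambda$.
\begin{enumerate}
\item[(a)] Suppose an isomorphism $\Phi$ of domains satisfies
$$s\circ\Phi=g_1s',\qquad b\circ\Phi=g_2b'$$
for invertible holomorphic matrices $g_1,g_2$. Then $(\Phi,g_1,g_2)$ commutes with the torus, and so carries $D'_\lambda$ to $D_\lambda$.
\item[(b)] Adding a coordinate $y$ to $A$ and the component $y$ to $s$ replaces $D_\lambda$ by $D_\lambda\times\C$.
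\item[(c)] Adding a coordinate to $B$ on which $s$ does not depend also replaces $D_\lambda$ by $D_\lambda\times\C$.
\end{enumerate}

\begin{prop}\label{glue}
The cycle $D_\lambda$ is saturated for the surjection
$$(F\oplus V)\otimes\O_M\to\Ob\oplus\,\pi^*\T.$$
The resulting cycle in $\Ob\oplus\,\pi^*\T$ is independent of the chart and of the complete family.
\end{prop}

\begin{proof}
We first fix the family. Let $\xi$ be a constant vector field on $A$. Apply (b), and then apply (a) with
$$\Phi(x,y,b)=(x+y\xi,y,b).$$
We find that $D_\lambda\times\C$ is invariant under the shear of $F\oplus\C$ by $\partial_\xi s$. So $D_\lambda$ is saturated in the $F$ direction.

By (a) and (b), any chart reduces to one in which $\partial_xs$ vanishes at the given point. The domains of two such charts can be identified over $B$, compatibly with the embeddings of $\M$. The isomorphism of their obstruction theories is then given by an invertible matrix $g_1$ with $s\equiv g_1s'$ modulo the square of the ideal of $\M$. The error can be absorbed in $g_1$ without changing $g_1|_\M$. Independence of the chart follows from (a).
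\medskip

Next, we add a parameter to the family. Suppose $V=V'\oplus\C w$, and that the subfamily over $V'$ is already complete. Let $c$ be \emph{any} local section of $V'\otimes\O_M$ with the same image as $w$ in $\pi^*\T$. We claim
\begin{equation}\label{rho}
D_\lambda=\rho_c^*D'_\lambda,\qquad\text{where}\quad\rho_c(v'+\tau w)=v'+\tau c.
\end{equation}
The argument is the vector field method of Thom and Mather.

By Lemma \ref{minors}, the map $\partial_bs$ factors as
$$V\otimes\O_\M\to\T_\M\to\Ob_\M,\qquad
\T_\M=R^1p_*\big(T_{\X/B}/JT_{\X/B}\big).$$
The restriction of $\T_\M$ to $M$ is the quotient of $\pi^*\T$ appearing in \eqref{kappa}. So $V'\otimes\O_\M\to\T_\M$ is surjective near $M$. By right exactness, every element of its kernel over $M$ lifts to its kernel over $\M$. Therefore $c$ extends to a section $\tilde c$ with the same image as $w$ in $\T_\M$.

It follows that $\partial_ws-\partial_{\tilde c}s$ vanishes in $\Ob_\M$. Hence there are a vector field $\eta$ along $A$ and a holomorphic matrix $a$ such that
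$$\xi=\partial_w-\partial_{\tilde c}+\eta\qquad\text{satisfies}\qquad\xi(s)=a\,s.$$
Flowing $A\times B'$ along $\xi$ for time $\tau$ gives a local isomorphism
$$\Phi\colon A\times B'\times\Delta\to A\times B.$$
Solving the linear equation $\xi(s)=as$ along the flow, we find
$$s\circ\Phi=g_1s',\qquad b\circ\Phi=b'+\tau(w-\hat c),$$
where $g_1=1$ and $\hat c=\tilde c$ at $\tau=0$. Now (c) and (a) give \eqref{rho}.

Apply \eqref{rho} with $w$ a trivial parameter. Then $c$ may be any section of the kernel of $V'\otimes\O_M\to\pi^*\T$, and $\rho_c^*D'_\lambda=\rho_0^*D'_\lambda$. So $D'_\lambda$ is invariant under translation by $c$. This proves saturation.

Finally, \eqref{rho} shows that two complete families with disjoint cuts define the same cycle, as both are subfamilies of their combination. By Lemma \ref{exist}, any two complete families can be compared in this way with a third.
\end{proof}

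\begin{proof}[Proof of Theorem \ref{key}]
Choose a surjection $F\to\Ob$ from a vector bundle on $M$. By Proposition \ref{glue}, the $D_\lambda$ glue to analytic cycles in $F\oplus\pi^*E$. Each is invariant under a $\C^*$ acting on the fibres with positive weights. The ideals of its components are therefore graded. Since $M$ is proper, they are algebraic by GAGA.

By compactness, Lemma \ref{fan} holds over all of $M$. The orbits $(u,1)\cdot D_{\lambda_k}$ then give a chain of rational equivalences from $D_0$ to $D_\infty$.

Let $\Gamma$ be the intersection of the support of $D_\infty$ with $\pi^*E$, and let
$$\gamma=0_F^!D_\infty.$$
Since $0^!D_0=[M]^{vir}$, we obtain (i). Part (ii) holds because $D_\infty$ is the specialisation of the normal cone of $\M$, and specialisation commutes with Gysin maps.

For (iii), write $s(x,b)=s(x,0)+\sigma(x,b)\,b$ in a chart. The shear by $\sigma$ commutes with the diagonal $\C^*$. So $D_1$ is the pull-back of $\cone$ by
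$$(f,v)\mapsto f-\kappa(v),$$
and $0_F^!D_1=\kappa^!\cone$. By Lemma \ref{fan}, the cycle just above slope 1 is the normal cone used to define $0^!_FD_1$.

If $\lambda=i/j>1$ and $(t^is,t^jb)$ tends to $(f,v)$, then $(t^js,t^jb)$ tends to $(0,v)$. So $D_\lambda$ lies in $F\times_M\kappa^{-1}\cone$. The rest of the chain of rational equivalences therefore lies there too, which proves (iii).
\end{proof}

\subsection{Negative curves}\label{neg}
This subsection is vacuous if $-K_X$ is nef.

Given a complete family, call $(z,v)\in Z\times V$ \emph{negative} if $z$ has a subcycle $z'$ of negative anticanonical degree such that $(z',v)\in\Sp(\ZZ')$. Here $\ZZ'$ is the relative cycle space near $z'$. Every point of $\Sp(\ZZ^-)$ is negative.

\begin{prop}\label{vanish}
For $N$ large, the negative points form a saturated algebraic subset $\Lambda^-\subset E|_Z$, independent of the families. The map
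$$0^!\colon A_*(\Lambda^-)\otimes\Q\to A_*(Z)\otimes\Q$$
is zero.
\end{prop}

\begin{proof}
Consider a decomposition $\beta=\beta'+\beta''$ into effective classes with $d_{\beta'}<0$, allowing $\beta''=0$. We use primes for the objects attached to $\beta'$. The holomorphic Euler characteristics of subschemes of class $\beta'$ are bounded below, say by $1-h'$. Let
$$M'=\Mbar_h(X,\beta'),\qquad h\le h'.$$
There are finitely many choices of $(\beta',h)$.

In a chart for $M'$, let $\U\subset\M'$ be the closure of the locus where the full derivative of $s$ is surjective. It has dimension $d_{\beta'}+\dim V$. The set $F\times\Sp(\U)$ behaves under (a), (b) and (c) exactly as $D_\lambda$ does. So, by the proof of Proposition \ref{glue} and GAGA, the sets $\Sp(\U)$ glue to a saturated algebraic subset of $\pi^*E'$. Its image $\Lambda'\subset E'$ satisfies
\begin{equation}\label{small}
\dim\Lambda'\le d_{\beta'}+e'<e'.
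\end{equation}

Let $W=Z'\times Z''$. For $N$ large, there is a restriction map $\T\twoheadrightarrow\T'$ over $W$. Let $\Lambda_W\subset E|_W$ be the preimage of $\Lambda'$. We claim the negative points are the union of the images of the $\Lambda_W$.

These images are clearly negative. Conversely, let $(z',v)\in\Sp(\ZZ')$ with $z'$ of negative degree. By curve selection, it is a limit along an arc in $\ZZ'$. After a base change, the cycles of the arc contain a family of integral curves $C(\tau)$ of negative degree, whose normalisations extend to an arc of stable maps. The flat limit of $C(\tau)$ is a subscheme of $X$, so the genus satisfies the bound above for its class. By Lemma \ref{onto}, the arc of maps lies in the corresponding $\U$. The claim follows, and with it the first statement.
\medskip

With rational coefficients, every class on $\Lambda^-$ comes from classes $\alpha$ on the $\Lambda_W$. Choose an affine space bundle $\tilde W\to W$ with affine total space. Pull-back to $\tilde W$ is an isomorphism on Chow groups. Over $\tilde W$, the surjection $E'\to\T'$ lifts to $\rho\colon E'\to E$. Then
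$$0_E^!\,\alpha=0_{E'}^!\,\rho^!\alpha,\qquad
\rho^!\alpha\in A_*(\tilde W\times_{Z'}\Lambda').$$

Let $\bar\Lambda'$ be the closure of $\Lambda'$ in $\PP(E'\oplus\O)$, and extend $\rho^!\alpha$ to a class $\bar\alpha$ on $\tilde W\times_{Z'}\bar\Lambda'$. By \cite[Proposition 3.3]{Fu}, $0_{E'}^!\rho^!\alpha$ is the push-forward of
$$c_{e'}(Q)\cap\bar\alpha,$$
where $Q$ is the universal quotient bundle. But $Q$ is pulled back from $\bar\Lambda'$, which has dimension less than $e'$ by \eqref{small}. Any subvariety in $\bar\alpha$ has a resolution which maps to a resolution of its image in $\bar\Lambda'$. The class $c_{e'}(Q)$ is zero in the Chow ring of the latter. Hence $0_E^!\,\alpha=0$.
\end{proof}

\subsection{The definition}
Let $\Lambda\subset E|_Z$ be the image of $\Gamma$. By Theorem \ref{key}(ii), it lies locally in $\Sp(\ZZ)$. By Section \ref{trans},
$$\dim(\Lambda\setminus\Lambda^-)\le d+e.$$
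So the restriction of the class $\pi_*\gamma$ to $\Lambda\setminus\Lambda^-$ is a well-defined cycle. Its components are components of $\Lambda$, and so are conic and saturated.

\begin{defn}
The \emph{Behrend cycle} $\cc(M)$ is the closure in $E$ of the restriction of $\pi_*\gamma$ to $\Lambda\setminus\Lambda^-$.
\end{defn}

In a complete family, there are numbers $m_S(M)$ such that
$$\pi_*[\M]^{vir}=\sum_{S\text{ principal}}m_S(M)\,[S]$$
up to a class on $\ZZ^-$. Specialising and using Theorem \ref{key}(ii), we find
\begin{equation}\label{local}
\cc(M)=\sum_{S\text{ principal}}m_S(M)\,\Sp[S]\qquad\text{outside }\Lambda^-.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}\,(i) and (ii)]
Formula \eqref{local} and the definition of $\Lambda^-$ involve only the germ of $X$ along $|z|$. This gives (i). It also shows that $\cc(M)$ is independent of $N$, since a family which is complete for one value of $N$ is complete for the smaller ones.

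The difference $\pi_*\gamma-\cc(M)$ comes from $\Lambda^-$. So
$$\pi_*[M]^{vir}=0^!\pi_*\gamma=0^!\,\cc(M)$$
modulo torsion, by Theorem \ref{key}(i) and Proposition \ref{vanish}. If $-K_X$ is nef, then $\Lambda^-$ is empty and the equality is exact.
\end{proof}

\section{BPS cycles}\label{three}

\subsection{Nonsingular curves}
By \eqref{local}, it remains to compute the multiplicities $m_S$. The basic case is the contribution of a nonsingular curve found in \cite[Section 4.2]{PT1} and \cite{Pa}.

\begin{lem}\label{smooth}
Let $S$ be a principal component whose general member is a nonsingular connected curve $C$ of genus $g$, with multiplicity 1. Then
\begin{align*}
\sum_nm_S(P_n(X,\beta))\,q^n&=q^{1-g}(1+q)^{2g-2+d},\\
\sum_hm_S(\Mbar_h(X,\beta))\,u^{2h-2}&=u^{2g-2}\left(\frac{\sin(u/2)}{u/2}\right)^{2g-2+d}.
\end{align*}
\end{lem}

\begin{proof}
By Lemma \ref{onto}, we can choose $C\subset X_b$ so that $V$ surjects onto $H^1(N_C)$. Near $C$, the space $S$ is then the nonsingular relative Hilbert scheme. Let $\CC\to S$ be the universal curve, and write $K$ for the canonical bundle of $X_b$.

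A flat deformation of a line bundle on $C$ is locally cyclic, so is a line bundle on a deformation of $C$. For $n=1-g+k$, the space $\M$ is therefore the $k$th symmetric product of $\CC/S$. It is nonsingular, of dimension $k$ more than expected. At $F=\O_C(D)$, the virtual tangent space is
$$R\Gamma(F)-R\Gamma(F\otimes K)^*-R\operatorname{Hom}(F,F).$$
Up to terms which are trivial over $S^kC$, this equals
$$H^0(\O_D(D))-H^0(K_C\otimes K^{-1}|_D).$$
The first term is the tangent space of $S^kC$. The second is the tautological bundle of a line bundle of degree $2g-2+d$, whose top Chern class has degree $\binom{2g-2+d}k$. The first formula follows.

For stable maps, $\M$ is the space of degree 1 maps to the fibres of $\CC/S$. The multiplicity in genus $g+k$ is
$$\int_{[\Mbar_{g+k}(C,[C])]^{vir}}c_{2k}\big(-R\Gamma(f^*N_C)\big).$$
These are the integrals evaluated in \cite[Theorems 1 and 3]{Pa}, with the stated result.
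\end{proof}

\subsection{Results}
In a complete family, let $\ZZ_g$ be the union of the principal components whose general member is a nonsingular connected curve of genus $g$ with multiplicity 1.

\begin{proof}[Proof of Theorem \ref{B}]
Fix $z\in\Chow^\circ$ and $n_0\ge1$. We work modulo $q^{n_0+1}$, so only finitely many spaces occur in \eqref{log}. Choose $N$ large enough for all of them, and a family complete at $z$. We compute the coefficient in $\mathsf F_\beta(q)$ of each principal $S$ in \eqref{local}.

Suppose the general member of $S$ is disconnected, say $y=y_1+y_2$ with disjoint supports. A stable pair whose cycle is near a subcycle of $y$ is a union of pairs near $|y_1|$ and near $|y_2|$. Its complex $\G$ is the direct sum of the two. The generating series of these moduli spaces, with their obstruction theories, is therefore the product over $B$ of two series. Its logarithm is the sum of their logarithms, and has no term near $y$. So the coefficient of $S$ vanishes.

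Otherwise the general member is $mC$, with $C$ nonsingular and connected. If $d>0$, then $m=1$ because $S$ is principal. If $d=0$, then $m=1$ because the limit $z$ is not a multiple. Only $k=1$ contributes to \eqref{log}, and Lemma \ref{smooth} gives
\begin{equation}\label{bps}
\mathsf F_\beta(q)=\sum_{g\ge0}\Sp[\ZZ_g]\ q^{1-g}(1+q)^{2g-2+d}
\end{equation}
near $z$, outside $\Lambda^-$, and modulo $q^{n_0+1}$.

The series $q^{1-g}(1+q)^{2g-2+d}$ are unitriangular. So \eqref{bps} expresses $\Sp[\ZZ_g]$ as a universal linear combination of the coefficients of $q^n$ in $\mathsf F_\beta(q)$ for $n\le1-g$. Let $\bb_{g,\beta}$ be this combination. It is a global algebraic cycle, independent of $n_0$, and it vanishes for large $g$. Locally, it is $\Sp[\ZZ_g]$ with the components inside $\Lambda^-$ removed. Hence it is effective with integer coefficients. As $n_0$ was arbitrary, the formula of the Theorem holds.

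If $z$ lies under the support of $\bb_{g,\beta}$, it is a limit of nonsingular connected curves of genus $g$. The stable limit is a connected genus $g$ stable map with cycle $z$. The flat limit is a subscheme with cycle $z$ and holomorphic Euler characteristic $1-g$. For an integral curve $C$, these give $g\ge g(\bar C)$ and $g\le g(C)$ respectively.
\end{proof}

Connected stable maps have connected images. So the same argument, with the second formula of Lemma \ref{smooth}, proves the following.

\begin{prop}\label{GW}
Let $d_\beta\ge0$. Over $\Chow^\circ$,
$$\sum_h\cc(\Mbar_h(X,\beta))\,u^{2h-2}=
\sum_g\bb_{g,\beta}\,u^{2g-2}\left(\frac{\sin(u/2)}{u/2}\right)^{2g-2+d_\beta}.$$
\end{prop}

\subsection{Remarks}
For $d_\beta>0$, Proposition \ref{GW} shows that primary insertions evaluate on $\nn_{g,\beta}$ to the BPS invariants defined from Gromov-Witten theory in \cite{Pa}. No hypothesis on the other curves of $X$ is needed.
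\medskip

The class $\nn_{g,\beta}$ need not be effective, since $0^!$ is an excess intersection. But a cycle of dimension $d+e$ over a variety of dimension $d$ is a sum of restrictions of $E$. So every component of $Z$ of the expected dimension occurs in $\nn_{g,\beta}$ with a nonnegative coefficient.
\medskip

At a multiple cycle with $d_\beta=0$, formula \eqref{local} still holds, but principal components with general member $mC$ can occur. The local BPS numbers for multiple covers studied in \cite{BP} take both signs, so we do not expect effectivity there in all genera.

\section{Calabi-Yau 3-folds}\label{four}

\subsection{Characteristic cycles}
Let $K_X\cong\O_X$, and let $M$ be a product of moduli spaces of pairs. Serre duality identifies $\Ob$ with $\Omega_M$. We first represent covectors on $\PP$ by deformations of $X$.

\begin{lem}\label{theta}
In a Zariski neighbourhood of any $z\in Z$, there is a map $\theta\colon\Omega_\PP\to E$, independent of $M$, such that $\kappa\circ\theta$ agrees with
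$$\pi^*\colon\Omega_\PP\to\Omega_M$$
at every point of $M$.
\end{lem}

\begin{proof}
The points of $\PP$ are forms $R(f,g)$ on the Grassmannian of pencils of linear forms $\langle f,g\rangle$. The Chow form of $z$ vanishes exactly when $\{f=g=0\}$ meets $|z|$. For general $f,f',g,g'$, the function
$$h=\frac{R(f,g)\,R(f',g')}{R(f,g')\,R(f',g)}$$
is a unit near $z$.

The differentials $d\log h$ span $\Omega_\PP|_z$. Indeed, if they all kill a tangent vector $\dot R$, then $\dot R/R$ is the sum of a function of $f$ and a function of $g$. Since it depends only on the pencil, it is constant. So it suffices to lift each $d\log h$.

Let $H,H'\subset X$ be the divisors of $f,f'$, and let $\psi=g/g'$. On
$$U=X\setminus\{ff'=gg'=0\},$$
let $\eta\in H^1(U,\Omega^2_X)$ be the difference of the Gysin images of $d\log\psi|_H$ and $d\log\psi|_{H'}$. The volume form turns $\eta$ into a class $v\in H^1(U,T_X)$. Since $|z|\subset U$, this is a section of $\T$ near $z$.

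Let $\alpha$ be a first order deformation of a pair. Let $\FF$ be the underlying family of sheaves, with class $\alpha_F\in\operatorname{Ext}^1(F,F)$. By additivity of the trace along $I^\bullet\to\O_X\to F$,
$$\langle\kappa(v),\alpha\rangle=\pm\int_X\tr\big(\alpha_F\circ\at(F)\big)\wedge\eta,$$
with a universal sign. The trace has support on the curve. It is the component of the local Chern character $\ch_2(\FF)$ of degree 1 along the base.

By the projection formula, the integral is a difference of integrals over $H$ and $H'$. The derived restriction $\FF|_H$ has finite support, and the residue formula for traces \cite{ALJ} gives
$$\int_H\ch_2(\FF|_H)\wedge d\log\psi=d\log\det\big(\psi\,\big|\,R\Gamma(\FF|_H)\big).$$
The determinant is $R(f,g)/R(f,g')$. Hence $\kappa(v)=\pm\pi^*d\log h$. Both sides are additive over the factors of $M$.
\end{proof}

We normalise the characteristic cycle $\Ch$ so that $(-1)^{\dim S}\Eu_S$ corresponds to the conormal variety of $S$.

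\begin{proof}[Proof of Theorem \ref{A}\,(iii)]
Embed $M$ in $\PP^r\times\PP$ so that $\pi$ is the second projection. Behrend \cite[Section 4]{Beh} proves that the cone $\cone$, represented in the cotangent bundle of $\PP^r\times\PP$, is $\Ch(\chi^B)$.

By the direct image theorem for characteristic cycles \cite{Sa,KS}, the set
$$L=\pi\big((\pi^*)^{-1}\cone\big)\subset\Omega_\PP$$
is isotropic, and
$$\Ch(\pi_*\chi^B)=\pi_*(\pi^*)^!\,\cone$$
as cycles on $L$.

By Theorem \ref{key}(iii), $\theta^!\gamma=(\kappa\theta)^!\cone$. By Lemma \ref{theta}, all maps on the line joining $\kappa\theta$ to $\pi^*$ give the same preimage of $\cone$. So this class equals $(\pi^*)^!\cone$. Pushing forward, and recalling that $\Lambda^-$ is empty, we find
\begin{equation}\label{cc}
\theta^{-1}(\Lambda)\subset L,\qquad\theta^!\,\cc(M)=\Ch(\pi_*\chi^B).
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
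Apply $\theta^!$ to Theorem \ref{B}. Since $\Ch$ is injective, \eqref{cc} shows that $\mathsf F^B_\beta(q)$ has the stated form, with
$$\Ch(n_g)=\theta^!\,\bb_{g,\beta}.$$
The support of $\bb_{g,\beta}$ lies in finitely many of the sets $\Lambda$. By \eqref{cc}, its preimage under $\theta$ has dimension at most $\dim\PP$, which is the expected dimension. So $\theta^!\,\bb_{g,\beta}$ is a proper pull-back of an effective cycle by a map of nonsingular varieties. It is therefore effective.
\end{proof}

\subsection{Isolated curves}
\begin{proof}[Proof of Theorem \ref{D}]
Take a family complete at $C$. Since $C$ is isolated, we may assume that $\ZZ\to B$ is finite. Then
$$\Sp[\ZZ_g]=\deg(\ZZ_g/B)\cdot[\{C\}\times V].$$
Applying $\theta^!$ gives $n_{g,C}=\deg(\ZZ_g/B)$. By Proposition \ref{dim}, the fibre of $\ZZ$ over a general $b$ consists of nonsingular curves. The degree counts the connected ones of genus $g$.

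Now let $C$ be integral. The space $P_{1-g(C)}(X,\beta)$ has the single point $(\O_C,1)$ over $C$, and agrees there with the Hilbert scheme. The space $\Mbar_{g(\bar C)}(X,\beta)$ has the single point $\bar C\to X$ over $C$, without automorphisms. At an isolated point of a space of virtual dimension 0, the virtual degree is the length. By \eqref{range}, these lengths are the lowest coefficients in Theorem \ref{B} and Proposition \ref{GW}. We obtain (i) and (ii).

If $C$ is locally planar, it has an abstract deformation to an integral curve with $\delta$ nodes. Since $V$ surjects onto $H^1(C,T_X)$, the embedding of $C$ extends along this deformation into the fibres of $\X$. So there is a $\delta$-nodal curve $C'\subset X_{b'}$ near $C$.

Normalising $j$ of the nodes gives $\binom\delta j$ stable maps of genus $g(C)-j$. Each is isolated among maps to $X_{b'}$. The virtual dimension is 0, so each deforms to every nearby $X_b$. The deformed maps are finite and birational onto their images. For general $b$ the images are nonsingular, so the maps are embeddings. They give $\binom\delta j$ distinct curves of genus $g(C)-j$, which proves (iii).
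\end{proof}

In an irreducible class, $n_{0,C}$ is the $\chi^B$-weighted Euler characteristic of the compactified Jacobian of $C$ \cite{PT3}. For an isolated rational curve with arbitrary singularities, it therefore equals the length of $\Mbar_0(X,\beta)$ at the normalisation.

\appendix
\section{Analytic families}

We recall how the moduli spaces are constructed for a reglued family $\X\to B$ near $|z|$. The space $\ZZ$ is Barlet's \cite{Ba}.

Choose small discs transverse to $|z|$, meeting every component and avoiding the cuts. After shrinking $\X$, they form a relative divisor $H$ which is ample on every cycle near $z$. The fibre $M_z$ of $\pi$ is compact. So there is a $k$ such that, for every pair in $M_z$, the sheaf $F(kH)$ is globally generated and has no higher cohomology.

Consider the relative Douady space \cite{Po} of compactly supported quotients of $\O(-kH)^{\oplus r}$, where $r=\chi(F(kH))$. Take the open set of pure quotients for which the $r$ sections form a basis of $H^0(F(kH))$. The sections of $F$ form a linear space over it, and the stable pairs are an open subset of that. The quotient by the free action of $GL_r$ is the relative moduli space of pairs.

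For stable maps, we use the Douady space of $\X\times\PP^{r-1}$ in the same way, embedding the domain by a power of $\omega_C(3f^*H)$. For products, we take fibre products over $B$.

Since $M_z$ is compact, it has a neighbourhood $\M$ which is proper over a neighbourhood of $(z,0)$ in $\ZZ$. Nothing is lost in this shrinking. Over an arc in $\ZZ$ centred at $(z,0)$, all the pairs or maps lie on a fixed thickening of a family of curves which is projective over the disc. Their moduli space is proper over the disc, so they all lie in $\M$ for small $\tau$. The multiplicities $m_S$ can be computed at such points.

Atiyah classes and cotangent complexes are available on complex spaces \cite{BuF}. The complex $\G$ has proper support, so $Rp_*\G$ is perfect and relative duality applies. The morphism
$$(Rp_*\G)^\vee\to L_{\M/B}$$
is then defined as in \cite{PT1,HT,BehGW}. Whether it is an obstruction theory is tested on Artinian bases, where the proofs in those papers apply unchanged. The class $[\M]^{vir}$ is the Gysin pull-back of the relative intrinsic normal cone \cite{BF}, taken in Borel-Moore homology.

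\end{document}
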